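\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Betti numbers of path spaces and entropy]{An entropy formula for the Betti numbers of path spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C22, 37D40, 58E05, 55P35, 37B40}
\keywords{Path spaces, geodesic flow, topological entropy, Morse inequalities, mean index}

\begin{abstract}
We compute the exponential growth rate of the homology of the space $\Omega_T(p,q)$ of paths of length at most $T$ between two points of a closed Riemannian manifold. For every smooth metric, in every dimension and over every field, the sum of the Betti numbers, averaged over $p$ and $q$, grows at the rate of the topological entropy of the geodesic flow. This answers a question of Paternain for these spaces. More generally, the growth of the Poincar\'e polynomial of $\Omega_T(p,q)$ is given by the pressure of the Morse index, and the number of components grows at the rate of the entropy of the geodesics without conjugate points.
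\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq 2$ with a $C^\infty$ Riemannian metric. For $p,q\in M$ and $T>0$ write $\Omega_T(p,q)$ for the space of paths from $p$ to $q$ of length at most $T$, and $b_k(T;p,q)$ for its $k$-th Betti number over a fixed field. Paternain asked how the sum of these Betti numbers grows as $T\to\infty$, and whether the growth depends on the metric \cite[\S 3.1]{BM}. Our aim is to find the exponential rate of this growth for an arbitrary metric. On average over the endpoints it is exactly the topological entropy $\htop$ of the geodesic flow. In fact, we determine the growth of the whole Poincar\'e polynomial: for every real $\beta$,
\begin{multline*}
\lim_{T\to\infty}\frac1T\log\int_T^{T+1}\!\!\int_{M\times M}\sum_k e^{\beta k}\,b_k(t;p,q)\,dp\,dq\,dt\\
=\max\Big\{0,\ \sup_\mu\big(h(\mu)+\beta\,\alpha(\mu)\big)\Big\}.
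\end{multline*}
Here $\mu$ runs over the invariant probability measures of the geodesic flow, $h(\mu)$ is the entropy of $\mu$, and $\alpha(\mu)$ is its \textit{mean index}, the average Morse index per unit length.

The upper bound comes from counting geodesics. Ma\~n\'e \cite{Mane} proved that the average number of geodesics of length at most $T$ between two points grows at the rate $\htop$, and Paternain \cite{Pat2} extended this to weighted counts. The classical lower bounds for the Betti numbers use the classes which survive in the full path space \cite{Gromov}, \cite{Pat1}. They give only polynomial growth when $M$ is, for example, a sphere or a torus, although $\htop$ may well be positive there. So the issue is whether the geodesics counted by Ma\~n\'e are visible in homology, or cancel each other almost as soon as they appear.

The closest earlier results belong to the theory of \textit{barcode entropy}, introduced by \c{C}ineli, Ginzburg and G\"urel \cite{CGG1}, \cite{CGG2}. Ginzburg, G\"urel and Mazzucchelli \cite{GGM} showed that the length filtration of the free loop space detects the entropy of every hyperbolic invariant set, and hence all of $\htop$ on surfaces. They also defined a version for paths and left its lower bound open. Meiwes \cite{Meiwes} and Fernandes \cite{Fernandes} proved lower bounds for chords between Lagrangian or Legendrian submanifolds containing stable and unstable discs of a hyperbolic set. In the other direction, \cite{CGG3} bounds barcode entropy from above by the entropy of a suitable measure. All of these lower bounds rest on hyperbolicity, which need not account for the entropy in higher dimensions. Indeed, for Hamiltonian diffeomorphisms the barcode of periodic orbits can miss the entropy altogether \cite{Cineli}. Our argument uses no hyperbolicity, and it keeps track of homological degree.

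Section 2 contains the basic facts on path spaces and on the mean index. The formula is proved in section 3. We start from exponentially many separated geodesics which are typical for an ergodic measure, as in the work of Katok \cite{Katok} and Newhouse \cite{New1}. The key step is to show that, after a small extension of such a geodesic at both ends, the Hessian of the energy has no exponentially small eigenvalue, even in the presence of zero Lyapunov exponents. These geodesics then survive when their endpoints are moved to a common pair of points, and they are too well isolated to cancel quickly. Apart from standard ergodic theory, the proof needs only finite dimensional Morse theory.

In section 4 we draw three consequences: the answer to Paternain's question, a formula for the number of components of $\Omega_T(p,q)$, and the existence of a single pair of points whose path spaces detect all of the entropy. The same question was asked in \cite{BM} for the free loop space. Our method depends on moving the two endpoints independently, and we do not settle that case.

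\section{Path spaces and the mean index}

Paths are of Sobolev class $H^1$ and homology is taken with coefficients in an arbitrary field. Reparametrization proportionally to arc length shows that $\Omega_T(p,q)$ contains the sublevel set $\{\int_0^1|\dot\gamma|^2\leq T^2\}$ of the energy as a homotopy equivalent subspace (see \cite{Anosov}), so Morse theory applies to it. For $s\leq t$ put
\[
r_k(s,t;p,q)=\rk\big(H_k(\Omega_s(p,q))\to H_k(\Omega_t(p,q))\big).
\]
Thus $r_k(t,t;p,q)=b_k(t;p,q)$, and $r_k$ can only increase when the interval $[s,t]$ shrinks. We write $b=\sum_k b_k$ and $r=\sum_k r_k$.

\begin{proposition}\label{move}
If $d(p,p')+d(q,q')\leq\delta$ and $s+2\delta\leq t$, then
\[
r_k(s,t;p,q)\leq r_k(s+\delta,t-\delta;p',q').
\]
\end{proposition}

\begin{proof}
Concatenation with minimal geodesics between $p$ and $p'$ and between $q$ and $q'$ gives maps
\[
\Omega_s(p,q)\to\Omega_{s+\delta}(p',q')\subset\Omega_{t-\delta}(p',q')\to\Omega_t(p,q).
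\]
Retracting the two doubled segments is a homotopy from the composite to the inclusion, through paths of length at most $s+2\delta$.
\end{proof}

The triples $(t,p,q)$ such that a geodesic of length exactly $t$ joins $p$ to $q$ form a closed set, which meets each slice $\{t\}\times M\times M$ in a null set. Off this set $b_k(t;p,q)$ is finite and, by Morse theory and Proposition \ref{move}, locally constant. Hence the integrals considered below are well defined.

Let $\phi^t$ be the geodesic flow on the unit tangent bundle $\pi:SM\to M$, and let $\gamma_v(t)=\pi\phi^t(v)$. A \textit{measure} will mean a $\phi^t$-invariant Borel probability measure on $SM$, and $h(\mu)$ is the entropy of $\phi^1$ with respect to $\mu$. Fix $\rho\in(0,1)$ smaller than half the injectivity radius.

Denote by $i(v,t)$ the Morse index of $\gamma_v|_{[0,t]}$ with fixed endpoints. The vector fields vanishing at one intermediate time form a subspace of codimension $n$, so
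\begin{equation}\label{additive}
0\leq i(v,s+t)-i(v,s)-i(\phi^sv,t)\leq n .
\end{equation}
Since $i(v,t)=0$ for $t\leq\rho$, it follows that $i(v,t)\leq n\lceil t/\rho\rceil$. By superadditivity we may define the \textit{mean index} of a measure $\mu$ as
\begin{equation}\label{mean}
\alpha(\mu)=\lim_{t\to\infty}\frac1t\int i(v,t)\,d\mu(v)=\sup_{t>0}\frac1t\int i(v,t)\,d\mu(v).
\end{equation}
This is the asymptotic Maslov index studied in \cite{CGIP}. We need the following elementary approximation.

\begin{proposition}\label{index}
For every $S>0$ there are a continuous function $\psi_S:SM\to\mathbb{R}$ and a constant $C_S$ such that, for all $v$ and $T$,
\[
\Big|\,i(v,T)-\int_0^T\psi_S(\phi^tv)\,dt\,\Big|\leq\frac{2nT}{S}+C_S .
\]
Consequently $|\alpha(\mu)-\int\psi_S\,d\mu|\leq 2n/S$, the function $\alpha$ is affine and continuous, and $i(v,T)/T\to\alpha(\mu)$ almost everywhere if $\mu$ is ergodic.
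\end{proposition}

\begin{proof}
The nullity of a geodesic segment is less than $n$, so $i(v,S)\leq i(w,S)\leq i(v,S)+n$ for all $w$ near $v$. A partition of unity gives a continuous function $j$ with $|j-i(\cdot,S)|\leq n$. Put $\psi_S=j/S$. For $u\in[0,S)$ cut $[0,T]$ at the points $u+mS$. By \eqref{additive}, $i(v,T)$ differs from the sum of $j(\phi^{u+mS}v)$ over the pieces of length $S$ by at most $2nT/S$ plus a constant depending on $S$. Averaging over $u$ gives the inequality. The other statements follow by integration and by Birkhoff's theorem, letting $S\to\infty$.
\end{proof}

Define the \textit{pressure of the index} by
\[
\mathcal{P}(\beta)=\sup_\mu\big(h(\mu)+\beta\,\alpha(\mu)\big),\qquad\beta\in\mathbb{R}.
\]
By the ergodic decomposition it suffices to take the supremum over ergodic measures. The variational principle gives $\mathcal{P}(0)=\htop$.

\section{The entropy formula for path spaces}

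\subsection{The space of broken geodesics}\label{broken}

For large $T$ put $N=\lceil 4T^2/\rho^2\rceil$ and $\tau=T/N$. Then $\tau\leq\rho^2/(4T)$, and both $N$ and $1/\tau$ are bounded by polynomials in $T$. We use a further parameter $\sigma\in[\tau/2,\tau]$ and write $\Theta=T+2\sigma$. For $p,q\in M$ and $x=(x_0,\dots,x_N)\in M^{N+1}$ set
\[
A_{p,q}(x)=\frac{d(p,x_0)^2}{2\sigma}+\sum_{i=1}^N\frac{d(x_{i-1},x_i)^2}{2\tau}+\frac{d(x_N,q)^2}{2\sigma}.
\]
On the open set $\{A_{p,q}<T\}$ all the distances in this formula are less than $\rho$. There $A_{p,q}$ is smooth, and it is the action $\frac12\int|\dot\gamma|^2$ of the broken geodesic $[-\sigma,T+\sigma]\to M$ from $p$ to $q$ which passes through $x_i$ at time $i\tau$. By \cite[\S16]{Milnor}, for $0<a<T$ there are homotopy equivalences
\begin{equation}\label{model}
\{A_{p,q}\leq a\}\simeq\Omega_{\sqrt{2\Theta a}}(p,q),
\end{equation}
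compatible with inclusions. The critical points of $A_{p,q}$ are the unbroken geodesics, and they have the same index as in the path space.

For $v\in SM$ put
\[
x^v=(\gamma_v(i\tau))_{0\leq i\leq N},\qquad p_v=\gamma_v(-\sigma),\qquad q_v=\gamma_v(T+\sigma).
\]
Then $x^v$ is a critical point of $A_{p_v,q_v}$ with value $\Theta/2$. Its Hessian is a symmetric operator $Q_\sigma$ on the Euclidean space $E_v=\bigoplus_{i=0}^NT_{\gamma_v(i\tau)}M$, which does not depend on $\sigma$. For $\xi\in E_v$ let $J$ be the broken Jacobi field with $J(i\tau)=\xi_i$ and $J(-\sigma)=J(T+\sigma)=0$. The second variation formula gives
\begin{equation}\label{hessian}
(Q_\sigma\xi)_i=J'(i\tau-0)-J'(i\tau+0).
\end{equation}

\subsection{Tempered geodesics}

For a Jacobi field $J$ along $\gamma_v$, not necessarily normal, write $\|J\|_t=(|J(t)|^2+|J'(t)|^2)^{1/2}$. Call $v$ \textit{$(C,\eps)$-tempered} if the space of Jacobi fields along $\gamma_v$ has a direct sum decomposition $J=J^-+J^+$ such that
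\begin{equation}\label{tempered}
\|J^-\|_t\leq Ce^{\eps t}\|J\|_s\quad\text{and}\quad\|J^+\|_s\leq Ce^{\eps t}\|J\|_t\qquad\text{for }0\leq s\leq t.
\end{equation}
This condition does not ask for any contraction.

\begin{proposition}\label{oseledets}
For every measure $\mu$ and every $\eps>0$ there is a measurable, almost everywhere finite function $C(v)$ such that almost every $v$ is $(C(v),\eps)$-tempered.
\end{proposition}

\begin{proof}
The maps $(J(0),J'(0))\mapsto(J(1),J'(1))$ form a bounded invertible linear cocycle over $\phi^1$. By the Oseledets--Pesin reduction theorem \cite[Theorem S.2.10]{KH}, there is a measurable linear change of coordinates $D$ which makes it block diagonal, with the singular values of the block of Lyapunov exponent $\chi$ lying in $[e^{\chi-\eps/3},e^{\chi+\eps/3}]$. Moreover, $\|D(\phi^jv)^{\pm1}\|\leq C_1(v)e^{\eps j/3}$ for all integers $j\geq0$. Let $J^-$ be the component of $J$ in the blocks with $\chi\leq0$, and $J^+$ the component in the others. In the new coordinates, $J^-$ grows by a factor of at most $e^{\eps/3}$ in each forward step, and so does $J^+$ in each backward step. This gives \eqref{tempered} for integers $s,t$, with constant $C_1(v)^2$. The general case follows because $\|J\|_t$ changes by a bounded factor in unit time.
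\end{proof}

\subsection{A spectral gap for the Hessian}

The operator $Q_\sigma$ decreases with $\sigma$, but only through the two ends of the geodesic. We show that along a tempered geodesic an eigenvector with small eigenvalue cannot be too small at both ends. Such an eigenvalue therefore moves away from zero as $\sigma$ varies. Averaging over a monotone parameter in this way is the idea behind Wegner's estimate \cite{Wegner} for random Schr\"odinger operators.

\begin{proposition}\label{gap}
Fix $C$ and $\eps>0$. For all sufficiently large $T$ and every $(C,\eps)$-tempered $v$, the operator $Q_\sigma$ has no eigenvalue in $[-e^{-5\eps T},e^{-5\eps T}]$ for at least half of the values $\sigma\in[\tau/2,\tau]$, in the sense of Lebesgue measure.
\end{proposition}

\begin{proof}
We first show that for large $T$, all $\sigma$ and all $\xi\in E_v$,
\begin{equation}\label{observe}
\|\xi\|\leq e^{2\eps T}\big(|\xi_0|+|\xi_N|+\|Q_\sigma\xi\|\big).
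\end{equation}
Let $J_{-1},J_0,\dots,J_N$ be the consecutive smooth pieces of the broken Jacobi field of $\xi$, each extended to a Jacobi field on all of $\mathbb{R}$. Thus $J_{-1}$ is the piece on $[-\sigma,0]$, and $J_i$ starts at $i\tau$ for $i\geq0$. Put $K_i=J_i-J_{i-1}$. Then $K_i(i\tau)=0$, so $\|K_i\|_{i\tau}=|(Q_\sigma\xi)_i|$ by \eqref{hessian}. For $0\leq k\leq N$ we compute $J_k^-$ from the left end and $J_k^+$ from the right end:
\[
J_k=J_{-1}^-+\sum_{i=0}^kK_i^-+J_N^+-\sum_{i=k+1}^NK_i^+ .
\]
Evaluating at time $k\tau$ and using \eqref{tempered} for each term, we get
\[
|\xi_k|\leq Ce^{\eps T}\Big(\|J_{-1}\|_0+\|J_N\|_T+\sum_{i=0}^N|(Q_\sigma\xi)_i|\Big).
\]
Since $J_{-1}(-\sigma)=0$ and $\sigma$ is small, $\|J_{-1}\|_0\leq 10|\xi_0|/\tau$. Likewise $\|J_N\|_T\leq10|\xi_N|/\tau$. The factors which are polynomial in $T$ are absorbed by $e^{\eps T}$, and \eqref{observe} follows.

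Next we differentiate in $\sigma$ with $\xi$ fixed. Only the two outer pieces depend on $\sigma$. The contribution of $J=J_{-1}$ to $\langle Q_\sigma\xi,\xi\rangle$ is $\langle J'(0),\xi_0\rangle$. The Jacobi field $K=\partial J/\partial\sigma$ satisfies $K(0)=0$ and $K(-\sigma)=J'(-\sigma)$. The Wronskian $\langle K',J\rangle-\langle K,J'\rangle$ is constant, so
\[
\frac{d}{d\sigma}\langle J'(0),\xi_0\rangle=\langle K'(0),\xi_0\rangle=-|J'(-\sigma)|^2 .
\]
For small $\sigma$ we have $|\xi_0|\leq2\sigma|J'(-\sigma)|\leq|J'(-\sigma)|$. The other end is symmetric, and hence
\begin{equation}\label{monotone}
\Big\langle\frac{dQ_\sigma}{d\sigma}\xi,\xi\Big\rangle\leq-|\xi_0|^2-|\xi_N|^2 .
\end{equation}

Put $\delta=e^{-2\eps T}$ and $\lambda=e^{-5\eps T}$, so that $\lambda\leq\delta/2$ for large $T$. If $\xi$ is a unit eigenvector with eigenvalue in $[-\lambda,\lambda]$, then \eqref{observe} gives $|\xi_0|+|\xi_N|\geq\delta/2$, and so $|\xi_0|^2+|\xi_N|^2\geq\delta^2/8$. List the $n(N+1)$ eigenvalues of $Q_\sigma$ in increasing order. Each is a Lipschitz function of $\sigma$, whose derivative almost everywhere equals the left side of \eqref{monotone} for a corresponding unit eigenvector \cite[II.5.4]{Kato}. So each eigenvalue is non-increasing, with derivative at most $-\delta^2/8$ while it lies in $[-\lambda,\lambda]$. It therefore lies there for a set of $\sigma$ of measure at most $16\lambda/\delta^2=16e^{-\eps T}$. For large $T$ we have $16n(N+1)e^{-\eps T}\leq\tau/4$, as required.
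\end{proof}

\subsection{Isolated critical points}

The next statement is a graded Morse theoretic form of the principle, used in \cite{CGG1} and \cite{GGM}, that isolated generators produce long bars. For a function $A$ we write $A^a=\{A\leq a\}$.

\begin{proposition}\label{isolated}
Let $A$ be a smooth function on a manifold, let $c\in\mathbb{R}$ and $\eta>0$, and assume that $A^{c+6\eta}$ is compact. Let $x_1,\dots,x_m$ be non-degenerate critical points of index $k$ with $|A(x_j)-c|<\eta$. Suppose that they are the centres of pairwise disjoint closed coordinate balls $\{\|\xi\|\leq R\}$ on which $\|\nabla A(\xi)\|\geq a\|\xi\|$, where $aR^2\geq40\eta$. Then
\[
\rk\big(H_{k-1}(A^{c-3\eta})\to H_{k-1}(A^{c-2\eta})\big)+\rk\big(H_k(A^{c+2\eta})\to H_k(A^{c+3\eta})\big)\geq m .
\]
\end{proposition}

\begin{proof}
Perturb $A$ by less than $\eta$, away from the balls, to a function $B$ which is Morse on $B^{c+5\eta}$ and has $c\pm\eta$ and $c\pm4\eta$ as regular values. Choose a Morse--Smale metric which on each ball lies between one half and twice the Euclidean metric. A gradient line joining $x_j$ to another critical point runs between the centre and the boundary of the ball around $x_j$. Along it $B$ changes by at least $\frac12\int_0^Ras\,ds\geq10\eta$.

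Let $C^t$ be the Morse complex spanned by the critical points with $B\leq t$. At regular levels $t\leq c+4\eta$ it computes $H_*(B^t)$, compatibly with inclusions. Let $V$ be the span of $x_1,\dots,x_m$. The estimate above shows that $\partial V\subset C^{c-4\eta}$, and that no $x_j$ occurs in the boundary of an element of $C^{c+4\eta}$.

Let $V_0$ be the kernel of the map $V\to H_{k-1}(C^{c-\eta})$ given by $x\mapsto[\partial x]$. This map factors through $H_{k-1}(C^{c-4\eta})$, so
\[
\rk\big(H_{k-1}(B^{c-4\eta})\to H_{k-1}(B^{c-\eta})\big)\geq m-\dim V_0 .
\]
For each $x$ in a basis of $V_0$ choose $y\in C^{c-\eta}$ of degree $k$ with $\partial y=\partial x$. Then $x-y$ is a cycle in $C^{c+\eta}$. The coordinate projection $C^{c+4\eta}\to V$ kills all boundaries and sends $x-y$ to $x$. Therefore
\[
\rk\big(H_k(B^{c+\eta})\to H_k(B^{c+4\eta})\big)\geq\dim V_0 .
\]
Since $|A-B|<\eta$, these two maps factor through the two maps in the statement.
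\end{proof}

\subsection{Homology classes from an ergodic measure}

We use Katok's entropy formula in the following form. Let $\mu$ be ergodic, $\kappa\in(0,1)$ and $\eps>0$. Then there is $r_1>0$ such that, for all large $T$, every Borel set $G$ with $\mu(G)\geq\kappa$ contains a finite set $\Sigma$ with
\begin{equation}\label{katok}
|\Sigma|\geq e^{(h(\mu)-\eps)T},\qquad\max_{0\leq t\leq T-1}d(\phi^tv,\phi^tw)>r_1\ \text{ for distinct }v,w\in\Sigma .
\end{equation}
To see this, choose $\vartheta>0$ such that $\phi^\vartheta$ is ergodic for $\mu$, which holds for all but countably many $\vartheta$ \cite{PS}. A maximal separated subset of $G$ gives a cover of $G$ by Bowen balls of $\phi^\vartheta$, and \cite[Theorem 1.1]{Katok} bounds the size of such a cover from below.

\begin{proposition}\label{classes}
Let $\mu$ be ergodic, $\kappa\in(0,1)$ and $\eps>0$. For all sufficiently large $T$ and every Borel set $G\subset SM$ with $\mu(G)\geq\kappa$ there exist $v\in G$, $\sigma\in(0,1/T]$, an integer $k$, and numbers $T<s<s'<T+1$ such that
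\[
s'-s\geq e^{-\eps T},\qquad|k-\alpha(\mu)T|\leq\eps T,
\]
\[
r_k\big(s,s';\gamma_v(-\sigma),\gamma_v(T+\sigma)\big)\geq e^{(h(\mu)-\eps)T}.
\]
Moreover, the Morse index of $\gamma_v|_{[-\sigma,T+\sigma]}$ is $k$ or $k+1$.
\end{proposition}

\begin{proof}
It suffices to prove this with $\eps$ replaced in the conclusion by a multiple of $\eps$ depending only on $n$. We use the notation of \S\ref{broken} and put
\[
\lambda=e^{-5\eps T}.
\]
Throughout, $T$ is taken large independently of $G$.

By Propositions \ref{index} and \ref{oseledets} there are constants $C$ and $T_0$, and a set $G_0$ of measure at least $1-\kappa/2$, such that every $v\in G_0$ is $(C,\eps)$-tempered and satisfies $|i(v,T)-\alpha(\mu)T|\leq\eps T$ for $T\geq T_0$. Choose $\Sigma\subset G\cap G_0$ as in \eqref{katok}. By Proposition \ref{gap} and Fubini's theorem there is a single $\sigma\in[\tau/2,\tau]$ such that $\|Q_\sigma^{-1}\|\leq1/\lambda$ for at least half of the $v\in\Sigma$. Fix this $\sigma$ and discard the other $v$.

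By \eqref{additive}, the index of $Q_\sigma$ lies between $i(v,T)$ and $i(v,T)+2n$, so it takes $O(T)$ values. Also $M\times M$ can be partitioned into $O(\lambda^{-16n})$ sets of diameter at most $\lambda^8$. Hence there is a subset $\Sigma'\subset\Sigma$ with
\[
|\Sigma'|\geq2e^{(h(\mu)-(80n+2)\eps)T}
\]
on which the index has a constant value $l$ and the pairs $(p_v,q_v)$ are within $\lambda^8$ of each other. Let $(p,q)$ be one of these pairs. We will find, for each $v\in\Sigma'$, a well isolated critical point of the single function $A_{p,q}$ near $x^v$.

Fix $v\in\Sigma'$ and write $Q=Q_\sigma$. For small $\xi\in E_v$ set
\[
F(\xi)=A_{p,q}\big((\exp_{\gamma_v(i\tau)}\xi_i)_i\big).
\]
The function $d^2$ has bounded derivatives near the diagonal, and $D^2F$ is block tridiagonal. So there is a number $L=O(1/\tau)=O(T)$, independent of $v$, such that $\|Q\|\leq L$ and
\[
|F(0)-\Theta/2|\leq L\lambda^8,\qquad\|\nabla F(0)\|\leq L\lambda^8,\qquad\|D^2F(\xi)-Q\|\leq L(\|\xi\|+\lambda^8).
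\]
Note that $L\lambda\to0$ as $T\to\infty$. On the ball $\|\xi\|\leq2\lambda^2$ we thus have $\|D^2F-Q\|\leq\lambda/2$. The map $\xi\mapsto\xi-Q^{-1}\nabla F(\xi)$ is $\frac12$-Lipschitz on this ball and moves the origin by at most $L\lambda^7$. It has a fixed point $\xi^*$ with $\|\xi^*\|\leq2L\lambda^7\leq\lambda^2$. This is a non-degenerate critical point of $F$ of index $l$, and
\[
\|\nabla F(\xi)\|\geq\frac\lambda2\|\xi-\xi^*\|\qquad\text{for }\|\xi-\xi^*\|\leq\lambda^2 .
\]
Since $\|\nabla F\|\leq1$ on the ball, we also have
\[
|F(\xi^*)-\Theta/2|\leq L\lambda^8+2L\lambda^7<\lambda^6 .
\]
Let $B_v\subset\{A_{p,q}<T\}$ be the image of the ball $\|\xi-\xi^*\|\leq\lambda^2$.

The sets $B_v$ are pairwise disjoint. Indeed, $u\mapsto(\gamma_u(0),\gamma_u(\rho))$ is a continuous injection on the compact space $SM$. So \eqref{katok} gives a constant $r_2>0$, independent of $T$, such that for distinct $v,w\in\Sigma$ we have $d(\gamma_v(t),\gamma_w(t))\geq r_2$ at some $t\in[0,T]$. Then $x^v$ and $x^w$ differ by at least $r_2-2\tau$ in some coordinate, whereas $B_v$ lies within $2\lambda^2$ of $x^v$.

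Now apply Proposition \ref{isolated} to $A_{p,q}$ with
\[
c=\Theta/2,\qquad\eta=\lambda^6,\qquad a=\lambda/2,\qquad R=\lambda^2 .
\]
One of the two ranks, in degree $k=l-1$ or $k=l$, is at least $|\Sigma'|/2$. Under \eqref{model} the level $c+j\eta$ corresponds to the length $(\Theta^2+2\Theta j\eta)^{1/2}$. For $|j|\leq3$ these lengths lie in $(T,T+1)$, because $\eta$ is much smaller than $\sigma$. Consecutive ones differ by at least $\eta/2\geq e^{-31\eps T}$. Finally, $|k-\alpha(\mu)T|\leq\eps T+2n+1\leq2\eps T$.
\end{proof}

For a continuous function $\psi$ on $SM$ let $\Pr(\psi)=\sup_\mu(h(\mu)+\int\psi\,d\mu)$ be its topological pressure. The following theorem is due to Ma\~n\'e \cite{Mane} for $\psi=0$ and to Paternain \cite{Pat2} in general. We need only the upper bound.

\begin{theorem}\label{count}
If $\psi:SM\to\mathbb{R}$ is continuous and $\Pr(\psi)\geq0$, then
\[
\lim_{T\to\infty}\frac1T\log\int_{M\times M}\sum_\gamma\exp\Big(\int_0^{\ell(\gamma)}\psi(\dot\gamma(t))\,dt\Big)\,dp\,dq=\Pr(\psi),
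\]
where the sum is over the unit speed geodesics from $p$ to $q$ of length $\ell(\gamma)\leq T$.
\end{theorem}

We can now prove our main theorem, in which geodesics are replaced by homology classes. Put
\[
Z_\beta(t)=\int_{M\times M}\sum_ke^{\beta k}\,b_k(t;p,q)\,dp\,dq .
\]

\begin{theorem}\label{main}
For every closed connected $C^\infty$ Riemannian manifold, every coefficient field and every $\beta\in\mathbb{R}$,
\[
\lim_{T\to\infty}\frac1T\log\int_T^{T+1}Z_\beta(t)\,dt=\limsup_{T\to\infty}\frac1T\log Z_\beta(T)=\max\{0,\mathcal{P}(\beta)\}.
\]
\end{theorem}

\begin{proof}
Almost every pair $(p,q)$ is non-conjugate. For such a pair the Morse inequalities bound $b_k(T;p,q)$ by the number of geodesics from $p$ to $q$ of index $k$ and length at most $T$. By Proposition \ref{index},
\[
\sum_ke^{\beta k}b_k(T;p,q)\leq e^{|\beta|(2nT/S+C_S)}\sum_\gamma\exp\int_0^{\ell(\gamma)}\beta\psi_S(\dot\gamma(t))\,dt ,
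\]
and $\Pr(\beta\psi_S)\leq\mathcal{P}(\beta)+2n|\beta|/S$. If $\Pr(\beta\psi_S)$ is negative, add a positive constant to $\beta\psi_S$ to make its pressure zero. This only increases the sum. Applying Theorem \ref{count} and letting $S\to\infty$, we obtain
\[
\limsup_{T\to\infty}\frac1T\log Z_\beta(T)\leq\max\{0,\mathcal{P}(\beta)\}.
\]

It remains to prove that $\liminf\frac1T\log\int_T^{T+1}Z_\beta\geq\max\{0,\mathcal{P}(\beta)\}$. This lower limit is non-negative, since $b_0(t;p,q)\geq1$ once $t$ exceeds the diameter. Let $\mu$ be ergodic and $\eps>0$. For large $T$ apply Proposition \ref{classes} with $G=SM$, and call the resulting endpoints $p$ and $q$. Put $\delta=e^{-\eps T}/4$. By Proposition \ref{move},
\[
b_k(t;p',q')\geq r_k(s,s';p,q)\geq e^{(h(\mu)-\eps)T}
\]
whenever $d(p,p')\leq\delta/2$, $d(q,q')\leq\delta/2$ and $t\in[s+\delta,s'-\delta]$. These triples $(t,p',q')$ form a set of measure at least $c_0e^{-(2n+1)\eps T}$, where $c_0>0$ depends only on the metric. Therefore
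\begin{equation}\label{lower}
\int_T^{T+1}\!\!\int_{M\times M}b_k(t;p',q')\,dp'\,dq'\,dt\geq c_0\,e^{(h(\mu)-(2n+2)\eps)T}.
\end{equation}
Since $|k-\alpha(\mu)T|\leq\eps T$, the lower limit is at least
\[
h(\mu)+\beta\alpha(\mu)-(2n+2+|\beta|)\eps .
\]
Let $\eps\to0$ and take the supremum over ergodic $\mu$.
\end{proof}

\begin{remark}\normalfont
The right side in Theorem \ref{main} does not depend on the coefficient field. The classes we construct are only shown to persist over intervals of length $e^{-\eps T}$, with $\eps$ arbitrarily small. This is why the limit is taken after averaging in $t$. We do not know whether $\frac1T\log Z_\beta(T)$ itself always converges.
\end{remark}

\section{Consequences for the growth of path spaces}

\subsection{The total Betti number}

The case $\beta=0$ of Theorem \ref{main} answers Paternain's question for path spaces.

\begin{corollary}\label{total}
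For every $C^\infty$ metric on a closed manifold,
\[
\limsup_{T\to\infty}\frac1T\log\int_{M\times M}b(T;p,q)\,dp\,dq=\htop .
\]
In particular, the average total Betti number grows subexponentially if and only if the geodesic flow has zero topological entropy.
\end{corollary}

Together with Ma\~n\'e's formula, this says that the Morse inequalities on $\Omega_T(p,q)$ are sharp on the exponential scale, after averaging. It also shows that the growth depends on the metric on every $M$. By a theorem of Contreras \cite{Contreras}, $\htop>0$ for a $C^2$-open and dense set of metrics, and by rescaling every positive number occurs as the rate. On spheres and tori the rate $0$ occurs as well, for the round and the flat metrics.

\subsection{The number of components}

Let $\mathcal{D}\subset SM$ be the set of $v$ such that the whole geodesic $\gamma_v$ has no pair of conjugate points. Equivalently, $i(\phi^sv,t)=0$ for all $s$ and $t$. The set $\mathcal{D}$ is closed and invariant. Let $\htop(\mathcal{D})$ be the topological entropy of the flow on $\mathcal{D}$, taken to be $0$ if $\mathcal{D}$ is empty.

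\begin{corollary}
The number of path components of $\Omega_t(p,q)$ satisfies
\[
\lim_{T\to\infty}\frac1T\log\int_T^{T+1}\!\!\int_{M\times M}b_0(t;p,q)\,dp\,dq\,dt=\htop(\mathcal{D}).
\]
\end{corollary}

\begin{proof}
The lower limit is non-negative, as before. Let $\mu$ be an ergodic measure supported in $\mathcal{D}$, and apply Proposition \ref{classes} with $G=\supp\mu$. The segment it provides has index $0$, so $k=0$. By \eqref{lower} the lower limit is at least $h(\mu)$. By the variational principle it is at least $\htop(\mathcal{D})$.

Let $c$ be the upper limit. We may assume $c>0$. Since $b_0\leq\sum_ke^{\beta k}b_k$, Theorem \ref{main} gives $\mathcal{P}(-j)\geq c$ for every $j\geq1$. Choose measures $\mu_j$ with $h(\mu_j)-j\alpha(\mu_j)\geq c-1/j$. Entropy is bounded and $\alpha\geq0$, so $\alpha(\mu_j)\to0$ and $h(\mu_j)\geq c-1/j$. Let $\mu$ be a limit point of the $\mu_j$. Then $\alpha(\mu)=0$ by continuity, and $h(\mu)\geq c$ because entropy is upper semicontinuous for $C^\infty$ maps \cite{New2}. By \eqref{mean}, each of the open sets $\{v: i(v,t)>0\}$ has measure zero. So $\mu$ is supported in $\mathcal{D}$ (compare \cite{CGIP}), and $\htop(\mathcal{D})\geq c$.
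\end{proof}

If the metric has no conjugate points, then $b_0(t;p,q)$ counts the homotopy classes of paths of length at most $t$, and $\mathcal{D}=SM$. In that case the corollary reduces to the theorem of Freire and Ma\~n\'e \cite{FM} that $\htop$ equals the volume growth rate of the universal cover.

\subsection{Fixed endpoints}

The average over the endpoints cannot simply be dropped, since there are metrics for which the number of geodesics between all pairs of points in an open set grows more slowly than $\htop$ predicts \cite{BP}. Nevertheless some pair always detects all of the entropy. In the spirit of the sequential barcode entropy of \cite{CGG2}, put
\[
\hbar(p,q)=\lim_{\eps\to0^+}\ \limsup_{T\to\infty}\frac1T\log r(T,T+e^{-\eps T};p,q).
\]
The outer limit exists by monotonicity in $\eps$. Note that $b(T;p,q)\geq r(T,T+e^{-\eps T};p,q)$.

\begin{corollary}
Let $\mu$ be an ergodic measure and $K=\pi(\supp\mu)$. Then $\hbar(p,q)\geq h(\mu)$ for a residual set of pairs $(p,q)\in K\times K$. Moreover,
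\[
\max_{(p,q)\in M\times M}\hbar(p,q)=\htop .
\]
\end{corollary}

\begin{proof}
Fix $\eps>0$ and $T_0$. Let $O$ be the interior in $M\times M$ of the set of pairs for which
\[
r(t,t+e^{-\eps t};p,q)\geq e^{(h(\mu)-\eps)t}\quad\text{for some }t\geq T_0 .
\]
By Baire's theorem, the first assertion follows once we know that $O\cap(K\times K)$ is dense in $K\times K$.

Let $U,V\subset M$ be open sets meeting $K$. Choose open sets $U',V'$ meeting $K$ whose closures lie in $U,V$. The sets $\pi^{-1}U'$ and $\pi^{-1}V'$ have positive measure. By ergodicity there is $\kappa>0$ such that
\[
G=\supp\mu\cap\pi^{-1}U'\cap\phi^{-T}(\pi^{-1}V')
\]
has measure at least $\kappa$ for arbitrarily large $T$. For such $T$ apply Proposition \ref{classes} with $\eps/2$ in place of $\eps$. As $\sigma\leq1/T$ and $\supp\mu$ is invariant, the resulting endpoints $p$ and $q$ lie in $U\cap K$ and $V\cap K$. Put $\delta=e^{-\eps T/2}/4$ and $t=s+\delta$. For large $T$ we have $t+e^{-\eps t}\leq s'-\delta$, so Proposition \ref{move} gives
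\[
r(t,t+e^{-\eps t};p',q')\geq e^{(h(\mu)-\eps/2)T}\geq e^{(h(\mu)-\eps)t}
\]
for all $(p',q')$ near $(p,q)$. Thus $(p,q)\in O$.

Now let $(p,q)$ be any pair and put $\eta=e^{-\eps T}$. By Proposition \ref{move},
\[
r(T,T+\eta;p,q)\leq b(T+\eta/2;p',q')
\]
whenever $p'$ and $q'$ are within $\eta/4$ of $p$ and $q$. Averaging over these pairs gives
\[
r(T,T+\eta;p,q)\leq c_1e^{2n\eps T}Z_0(T+\eta/2)
\]
with $c_1$ depending only on the metric. Hence $\hbar(p,q)\leq\htop$ by Corollary \ref{total}. Finally, a $C^\infty$ flow has an ergodic measure of maximal entropy \cite{New2}, and the first assertion applied to this measure shows that the bound is attained.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anosov} D. V. Anosov, Certain homotopies in the space of closed curves, Math. USSR-Izv. 17 (1981), 423--453.

\bibitem{BM} K. Burns and V. S. Matveev, Open problems and questions about geodesics, Ergodic Theory Dynam. Systems 41 (2021), 641--684.

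\bibitem{BP} K. Burns and G. P. Paternain, Counting geodesics on a Riemannian manifold and topological entropy of geodesic flows, Ergodic Theory Dynam. Systems 17 (1997), 1043--1059.

\bibitem{Cineli} E. \c{C}ineli, A generalized pseudo-rotation with positive topological entropy, preprint, 2023.

\bibitem{CGG1} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, Topological entropy of Hamiltonian diffeomorphisms: a persistence homology and Floer theory perspective, Math. Z. 308 (2024).

\bibitem{CGG2} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, On the growth of the Floer barcode, arXiv:2207.03613.

\bibitem{CGG3} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, From barcode entropy to metric entropy, arXiv:2507.13215.

\bibitem{Contreras} G. Contreras, Geodesic flows with positive topological entropy, twist maps and hyperbolicity, Ann. of Math. 172 (2010), 761--808.

\bibitem{CGIP} G. Contreras, J.-M. Gambaudo, R. Iturriaga and G. P. Paternain, The asymptotic Maslov index and its applications, Ergodic Theory Dynam. Systems 23 (2003), 1415--1443.

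\bibitem{Fernandes} R. Fernandes, Wrapped Floer homology and hyperbolic sets, preprint, 2025.

\bibitem{FM} A. Freire and R. Ma\~n\'e, On the entropy of the geodesic flow in manifolds without conjugate points, Invent. Math. 69 (1982), 375--392.

\bibitem{GGM} V. L. Ginzburg, B. Z. G\"urel and M. Mazzucchelli, Barcode entropy of geodesic flows, arXiv:2212.00943.

\bibitem{Gromov} M. Gromov, Homotopical effects of dilatation, J. Differential Geom. 13 (1978), 303--310.

\bibitem{Kato} T. Kato, \textit{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{Katok} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem{KH} A. Katok and B. Hasselblatt, \textit{Introduction to the modern theory of dynamical systems}, with a supplement by A. Katok and L. Mendoza, Cambridge University Press, 1995.

\bibitem{Mane} R. Ma\~n\'e, On the topological entropy of geodesic flows, J. Differential Geom. 45 (1997), 74--93.

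\bibitem{Meiwes} M. Meiwes, On the barcode entropy of Lagrangian submanifolds, arXiv:2401.07034.

\bibitem{Milnor} J. Milnor, \textit{Morse theory}, Ann. of Math. Studies 51, Princeton University Press, 1963.

\bibitem{New1} S. Newhouse, Entropy and volume, Ergodic Theory Dynam. Systems 8$^*$ (1988), 283--299.

\bibitem{New2} S. Newhouse, Continuity properties of entropy, Ann. of Math. 129 (1989), 215--235.

\bibitem{Pat1} G. P. Paternain, \textit{Geodesic flows}, Progress in Mathematics 180, Birkh\"auser, 1999.

\bibitem{Pat2} G. P. Paternain, Topological pressure for geodesic flows, Ann. Sci. \'Ecole Norm. Sup. 33 (2000), 121--138.

\bibitem{PS} C. Pugh and M. Shub, Ergodic elements of ergodic actions, Compositio Math. 23 (1971), 115--122.

\bibitem{Wegner} F. Wegner, Bounds on the density of states in disordered systems, Z. Phys. B 44 (1981), 9--15.

\end{thebibliography}

\end{document}
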